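# Bogomolov's inequality for rigid varieties with projective reduction

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $O$, uniformizer $\pi$, and arbitrary residue field $k$. Let $X$ be a connected smooth proper rigid $K$-space of dimension $d\ge2$. Suppose that $X$ has *projective reduction*, i.e., a flat formal model $\mathfrak X$ whose closed fiber $Y$ is projective, and fix an ample line bundle $H$ on $Y$. The scheme $Y$ may be reducible and nonreduced, $H$ need not lift to $\mathfrak X$, and $X$ need not be algebraic.

A torsion-free coherent sheaf $E$ of rank $r$ on $X$ has a Hilbert polynomial, computed on $Y$. This gives a slope $\mu(E)$ and a discriminant $\Delta(E)$, see §1. If $Y$ is smooth, then $\Delta(E)=(2rc_2-(r-1)c_1^2)\cdot H^{d-2}$, where $c_i$ are the Chern classes of the specialization of $E$. We prove, see 2.1, that every slope semistable $E$ satisfies
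$$\Delta(E)\ge0,\tag{0.1.1}$$
and that *a reflexive semistable $E$ with $\Delta(E)=0$ is locally free.*

Projective reduction is a non-archimedean substitute for the Kähler condition, see [Li], [HaL]. On a compact Kähler manifold both assertions follow from the existence of Hermite–Einstein metrics ([UY], [BS]). On a projective manifold one can use hyperplane sections instead. Neither tool is at hand on $X$. Nor can (0.1.1) simply be read off from $Y$, since in characteristic $p$ it fails for semistable sheaves in general.

**0.2.** There are two applications, see 2.2 and 2.3. The first is algebraic: on a projective variety of Picard number one, a semistable sheaf satisfies Bogomolov's inequality for *every* polarization of a good reduction. The second says that, for every $p$ and $d\ge3$, some smooth proper $p$-adic rigid space of dimension $d$ carries a coherent sheaf that is not a quotient of a vector bundle.

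**0.3.** The starting point is Beilinson's theorem [B] on relative continuous $K$-theory. That theorem, with [BEK] and [AMMN], identifies the obstructions to extending a rational $K$-class from the closed fiber of a smooth proper $p$-adic scheme to all its thickenings. They are linear conditions, given by the Hodge filtration. The $p$-adic variational Hodge conjecture requires one more step, from compatible systems of classes to compatible systems of sheaves. So one wants to know what is special about the classes of sheaves on a formal scheme. Our theorem gives nonlinear constraints on them, one for each polarization of the closed fiber.

These are necessary conditions only, and the variational Hodge conjecture is not settled here. We also do not prove the analogue of the remaining part of the Bando–Siu theorem, projective flatness in the case of equality.

**0.4.** Hilbert polynomials on $X$ and Langton's theorem in this setting are due to Li [Li]. Combined with known results on $Y$, Langton's theorem yields (0.1.1) in special cases. Examples are smooth $Y$ with $\operatorname{char}k=0$ ([Bo]), and $\mathfrak X$ smooth over Witt vectors with $r\le p$ ([La2]).

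We borrow the following ideas. Inequalities with an error term of order $r^2$ appear in [Ko] and [La1], and 3.1 follows the method of [La1]. Removing an error term by tensor powers goes back to [Bo], cf. [HL] 3.4. In §4 we adapt the argument of [RR], and the extensions in 5.2 are those of Chen and Sun [CS]. The example in 2.3 is a counterpart of Voisin's complex one from the appendix to [V].

## 1. Numerical preliminaries

We use the standard facts on formal models ([BL]), on irreducible components ([Co]), and GAGA for projective schemes over an affinoid algebra. A torsion-free, resp. reflexive, sheaf on $X$ is locally free off a closed analytic subset of codimension $\ge2$, resp. $\ge3$. Morphisms of reflexive sheaves extend across closed analytic subsets of codimension $\ge2$ (Hartogs' theorem, see [Lü]). All sheaves are coherent, and we set $E*F:=(E\otimes F)^{\vee\vee}$.

**1.1.** *Hilbert polynomials* (cf. [Li]). For a sheaf $\mathcal E$ on $\mathfrak X$, the class $[\operatorname{Coker}\pi]-[\operatorname{Ker}\pi]\in G_0(Y)$ is additive in $\mathcal E$ and vanishes on $\pi$-power torsion sheaves. So it depends only on the generic fiber $E$; denote it by $\operatorname{sp}(E)$. Direct images commute with the cone of $\pi$. Hence for a proper map $f:\mathfrak X'\to\mathfrak X$ of flat formal schemes
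$$\operatorname{sp}(Rf_*E')=f_*\operatorname{sp}(E').\tag{1.1.1}$$

Set
$$\chi_E(n):=\chi(Y,\operatorname{sp}(E)\otimes H^n)=\sum_i a_i(E)\frac{n^{d-i}}{(d-i)!},\qquad v:=a_0(\mathcal O_X).$$
We use the notation $a_i$ for sheaves on $Y$ as well. By (1.1.1), $\chi_E$ does not change if $\mathfrak X$ is replaced by its normalization, which is finite over it. So we may assume that $\mathfrak X$ is normal.

If the support of $E$ has codimension $c$, then $a_i(E)=0$ for $i<c$ and $a_c(E)>0$. If the support lies in an irreducible reduced $Z$ of codimension $c$, then by [F] A.2.7
$$a_c(E)=(\text{the generic length of }E\text{ along }Z)\cdot a_c(\mathcal O_Z).\tag{1.1.2}$$
In particular $a_0(E)=v\operatorname{rk}E$.

**1.2.** *Slopes.* Set $\deg E:=a_1(E)-a_1(\mathcal O_X)\operatorname{rk}E$ and $\mu(E):=\deg E/\operatorname{rk}E$. The degree is additive, takes values in a discrete subgroup of $\mathbb Q$, and is nonnegative on torsion sheaves. A torsion-free $E$ is *semistable* if $\mu(N)\le\mu(E)$ for all nonzero $N\subset E$.

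**Lemma.** *Let $L_1,\dots,L_s$ be nef line bundles on $Y$. When $N$ runs over the subsheaves of a fixed $E$, the coefficients of the monomials of degree $d-1$ in $\chi(\operatorname{sp}(N)\otimes L_1^{n_1}\otimes\dots\otimes L_s^{n_s})$ are bounded above.*

*Proof.* Let $\mathcal E$ be an $O$-flat model of $E$. Using the model $N\cap\mathcal E$, we represent $\operatorname{sp}(N)$ by a subsheaf of $\mathcal E/\pi$. Fix a finite filtration of $\mathcal E/\pi$ whose graded pieces are torsion-free sheaves of rank one on integral subschemes. Our subsheaf induces in each piece either $0$ or a subsheaf with quotient of dimension $\le d-1$. For such a quotient the coefficients in question are nonnegative, being intersection numbers of nef classes with an effective cycle. ∎

Thus the slopes of subsheaves of $E$ are bounded above, and Harder–Narasimhan filtrations exist by the usual argument.

**1.3.** Let $E_1,\dots,E_s$ be sheaves on $X$ that are locally free off a closed analytic subset $Z$ of codimension $\ge c\ge2$. Choose models $\mathcal E_j$, and let $f:\mathfrak X'\to\mathfrak X$ be the formal blow-up of the product of the Fitting ideals $\operatorname{Fit}_{\operatorname{rk}E_j}(\mathcal E_j)$. The strict transforms $\mathcal E'_j$ are vector bundles ([RG] I.5.4.3), and $f$ is an isomorphism over $X\smallsetminus Z$. The closed fiber $Y'$ is projective of dimension $d$. Let $\tau=[Y']+\tau_{d-1}+\dots$ be its Todd class ([F] 18.3).

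**Lemma.** *Let $T$ be an operation composed of tensor products, duals, and exterior powers. If a sheaf $F$ on $X$ is isomorphic to $T(E_1,\dots,E_s)$ on $X\smallsetminus Z$, then for $i<c$*
$$a_i(F)=\int_{Y'}\operatorname{ch}T(\mathcal E'_1,\dots,\mathcal E'_s)\cdot H^{d-i}\cap\tau.\tag{1.3.1}$$

*Proof.* Let $F'$ be the generic fiber of $T(\mathcal E'_1,\dots,\mathcal E'_s)$. By Riemann–Roch and (1.1.1), the right side equals $a_i(Rf_*F')$. The higher direct images are supported on $Z$. The sheaves $f_*F'$ and $F$ have the same double dual by Hartogs' theorem, and they coincide with it off $Z$. Sheaves supported on $Z$ do not contribute to $a_i$. ∎

Taking $c=2$, we get for torsion-free sheaves
$$\mu(E*F)=\mu(E)+\mu(F),\qquad \mu(E^\vee)=-\mu(E),\qquad \deg E=\deg\det E,$$
where $\det E:=(\Lambda^{\operatorname{rk}E}E)^{\vee\vee}$.

**1.4.** *The discriminant.* By (1.3.1), on $\operatorname{Pic}X$ one has $a_2(L)-a_2(\mathcal O_X)=\frac12q(L)+l(L)$ for a unique quadratic form $q$ and linear form $l$. For torsion-free $E$ of rank $r>0$ set
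$$\Delta(E):=q(\det E)-2r\big(a_2(E)-r\,a_2(\mathcal O_X)-l(\det E)\big),\qquad \delta(E):=\Delta(E)/r^2.\tag{1.4.1}$$
If $Y$ is smooth, this is the number from 0.1, by Riemann–Roch on $Y$. One has
$$\Delta(E)=\Delta(E^{\vee\vee})+2r\,a_2(E^{\vee\vee}/E)\ge\Delta(E^{\vee\vee}).\tag{1.4.2}$$

Suppose $E$ has a filtration with torsion-free graded pieces $E_i$ of ranks $r_i$. Set $w_i:=r_i/r$ and $\xi_i:=\frac1{r_i}\det E_i\in\operatorname{Pic}(X)\otimes\mathbb Q$. The expression in brackets in (1.4.1) is additive, so
$$\delta(E)=\sum_iw_i\,\delta(E_i)-\sum_{i<j}w_iw_j\,q(\xi_i-\xi_j).\tag{1.4.3}$$

For reflexive $E$, formula (1.3.1) with $c=3$ gives $\Delta(E)=(c_1^2-2r\operatorname{ch}_2)(\mathcal E')\cdot H^{d-2}\cap[Y']$. Therefore, for reflexive $E$ and $F$,
$$\Delta(E)=r^2a_2(\mathcal O_X)-a_2(E\otimes E^\vee),\qquad\delta(E^\vee)=\delta(E),\qquad\delta(E*F)=\delta(E)+\delta(F).\tag{1.4.4}$$

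We use the same notation for sheaves on a projective space polarized by $\mathcal O(1)$. There (1.4.2)–(1.4.4) are classical, and $q(\xi_i-\xi_j)=(\mu(E_i)-\mu(E_j))^2$.

## 2. The theorem and two applications

**2.1.** Let $X$, $\mathfrak X$, $H$ be as in 0.1.

**Theorem.** *(i) Let $E$ be a torsion-free sheaf on $X$ whose Harder–Narasimhan factors have ranks $r_i$ and slopes $\mu_i$. Then*
$$v\,\Delta(E)+\sum_{i<j}r_ir_j(\mu_i-\mu_j)^2\ge0.\tag{2.1.1}$$
*In particular, $\Delta(E)\ge0$ if $E$ is semistable.*

*(ii) A reflexive semistable $E$ with $\Delta(E)=0$ is locally free.*

The proof occupies §§3–6, and has three steps:

- A semistable sheaf has a model with semistable closed fiber. Projecting $Y$ to $\mathbb P^d$, one obtains Bogomolov's inequality up to an error which, after normalization, does not depend on the rank (§3).
- Since $\operatorname{char}K=0$, tensor products of semistable sheaves on $X$ are semistable. We choose a new model for each tensor power, and the error disappears (§4).
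- If $E$ is singular along $Z$, we blow up $Z$ and perturb $H$ by $\epsilon$ times the exceptional divisor. For a suitable extension of a tensor power of $E$, the discriminant drops by a multiple of $\epsilon^{c-2}$, where $c=\operatorname{codim}Z$. The sum in (2.1.1) stays of order at most $\epsilon^{2c-2}$. So (i) on the blow-up implies (ii) (§§5–6).

**2.2. Corollary.** *Let $\mathcal X$ be a smooth projective $O$-scheme with geometrically connected fibers of dimension $d\ge2$. Suppose $\mathcal X_K$ has Picard number one. Then the specialization of any slope semistable sheaf of rank $r$ on $\mathcal X_K$ satisfies $(2rc_2-(r-1)c_1^2)\cdot H^{d-2}\ge0$ for every ample $H$ on $\mathcal X_k$.*

*Proof.* On $\operatorname{Pic}\mathcal X_K$, the degree with respect to $H$ is a positive multiple of the usual degree. So, by GAGA, the sheaf is semistable in the sense of 1.2. ∎

**2.3.** Let $W$ be the ring of Witt vectors of $\bar{\mathbb F}_p$.

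**Corollary.** *Every abelian variety $Y$ of dimension $d\ge3$ over $\bar{\mathbb F}_p$ lifts to a formal abelian scheme $\mathfrak X$ over $W$ such that all reflexive sheaves on the generic fiber $X$ are locally free. The ideal of a point of $X$ is then not a quotient of a vector bundle.*

*Proof.* (i) Fix a lift of $Y$ to $W/p^2$, and set $M:=H^1_{\rm crys}(Y/W)\otimes\mathbb Q$. By Grothendieck–Messing theory ([M] V.1.10), its further formal lifts are classified by their Hodge filtrations $F\subset M$. These fill a nonempty $p$-adically open subset of the Grassmannian of $d$-planes in $M$.

Let $0<i<d$ and $0\ne\gamma\in\Lambda^{2i}M$. The condition $\gamma\in F^i\Lambda^{2i}M$ defines a proper Zariski closed subset of the Grassmannian. Indeed, $\bigcap_FF^i\Lambda^{2i}M$ is a proper $GL(M)$-submodule of the irreducible module $\Lambda^{2i}M$, hence is zero. The group $K_0(Y)$ is countable. So, by Baire's theorem, there is a lift $\mathfrak X$ for which no nonzero crystalline Chern class $c_i$, $i=1,2$, of an element of $K_0(Y)$ lies in $F^i$.

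(ii) A model of a sheaf $E$ on $X$ is a perfect complex. The schemes $X_n:=\mathfrak X\otimes W/p^n$ are projective, since a power of $H$ lifts to $X_n$. Thus $\operatorname{sp}(E)$ lifts to a virtual vector bundle on each $X_n$. Its crystalline Chern classes modulo $p^n$ are then de Rham Chern classes on $X_n$ (see [BO] §3), so they lie in the Hodge filtration. As this holds for all $n$, one has $c_i(\operatorname{sp}E)\in F^i$. Hence $c_1$ and $c_2$ vanish in cohomology.

Therefore all torsion-free sheaves on $X$ have degree $0$ and discriminant $0$. In particular they are semistable, and 2.1(ii) applies. If a vector bundle mapped onto the ideal of a point, the kernel would be reflexive, hence locally free. The residue field would then have projective dimension $\le2<d$, which is impossible. ∎

## 3. The Langton model

**3.1.** For a sheaf $F$ on $Y$ of pure dimension $d$ set $\hat\mu(F):=a_1(F)/a_0(F)$. Call $F$ *semistable* if $\hat\mu(N)\le\hat\mu(F)$ for all nonzero $N\subset F$.

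We use Bogomolov's inequality on projective space, which holds in every characteristic ([La1]): *a slope semistable torsion-free sheaf on $\mathbb P^d$ has nonnegative discriminant.* The base field is irrelevant here, since Harder–Narasimhan filtrations commute with field extensions.

**Proposition.** *There is a constant $C=C(Y,H)$ such that every semistable $F$ on $Y$ satisfies*
$$a_2(F)/a_0(F)\le\tfrac12\hat\mu(F)^2+C.$$

*Proof.* Replacing $H$ by $H^m$ divides both $a_2/a_0$ and $\hat\mu^2$ by $m^2$. So we may assume that $H=\nu^*\mathcal O(1)$ for a finite map $\nu:Y\to\mathbb P^d$. Choose $b\ge0$ and a surjection $\mathcal O(-b)^{\oplus s}\to\nu_*\mathcal O_Y$.

The sheaf $V:=\nu_*F$ is torsion-free and has the same Hilbert polynomial as $F$. Write $\mu$ for its slope, $e:=\operatorname{ch}_2(V)/\operatorname{rk}V$, and $1+t_1h+t_2h^2+\dots$ for the Todd class of $\mathbb P^d$. Then $\hat\mu(F)=\mu+t_1$ and $a_2(F)/a_0(F)=e+t_1\mu+t_2$. So it is enough to bound $e-\mu^2/2$.

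Let $V_1\subset V$ be the maximal destabilizing subsheaf. The $\mathcal O_Y$-submodule that it generates is a quotient of $V_1(-b)^{\oplus s}$, so has slope $\ge\mu_{\max}(V)-b$. As $F$ is semistable, $\mu_{\max}(V)\le\mu+b$.

Dually, let $V\to Q$ be the minimal destabilizing quotient. It yields a nonzero $\mathcal O_Y$-linear map $V\to\mathcal Hom(\nu_*\mathcal O_Y,Q)\subset Q(b)^{\oplus s}$. The image has slope $\ge\mu$ and $\le\mu_{\min}(V)+b$.

Thus the Harder–Narasimhan slopes $\mu_i$ of $V$ lie within $b$ of their weighted mean $\mu=\sum w_i\mu_i$. Bogomolov's inequality for the factors gives $e\le\frac12\sum w_i\mu_i^2\le\frac12(\mu^2+b^2)$. ∎

**3.2.** The next result is a form of Langton's theorem [Ln], cf. [Li]. We include the argument, which follows [HL] 2.B.

**Proposition.** *A reflexive semistable $E$ on $X$ has an $O$-flat model $\mathcal E$ with $\mathcal E/\pi$ semistable.*

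*Proof.* Let $\mathcal E^0$ be the double dual of any model. Locally $\mathcal E^0/\pi$ embeds in a free $\mathcal O_Y$-module. So it is pure of dimension $d$, because $\mathfrak X$ is normal.

Suppose $F^n:=\mathcal E^n/\pi$ is pure and not semistable. Let $B^n$ be its largest subsheaf of maximal $\hat\mu$. Then $Q^n:=F^n/B^n$ is pure, and its nonzero subsheaves have $\hat\mu<\hat\mu(B^n)$. Set $\mathcal E^{n+1}:=\operatorname{Ker}(\mathcal E^n\to Q^n)$. There is an exact sequence
$$0\to Q^n\xrightarrow{\ \pi\ }F^{n+1}\to B^n\to0,$$
so $F^{n+1}$ is pure. We must show that the process stops. Suppose it does not.

The sequence shows that $\hat\mu(B^{n+1})\le\hat\mu(B^n)$. Equality forces $B^{n+1}\cap Q^n=0$, i.e., $\pi:Q^n\to Q^{n+1}$ is injective. The numbers $\hat\mu(B^n)$ lie in a discrete set and exceed $\hat\mu(F^0)$, so they are eventually constant. From then on the $Q^n$ increase, so $a_0(Q^n)$, and hence $a_1(Q^n)$, become constant. The sheaves $\nu_*Q^n$ then have a common double dual on $\mathbb P^d$, and so they stabilize.

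After renumbering, all the maps $\pi:\mathcal E^n/\mathcal E^{n+1}\to\mathcal E^{n+1}/\mathcal E^{n+2}$ are isomorphisms. Therefore $\mathcal Q_n:=\mathcal E^0/\mathcal E^n$ is flat over $O/\pi^n$, and $\mathcal Q_{n+1}/\pi^n=\mathcal Q_n$. The limit is an $O$-flat coherent quotient of $\mathcal E^0$ with closed fiber $Q^0$. Since $\hat\mu(Q^0)<\hat\mu(F^0)$, its generic fiber is a quotient of $E$ of smaller slope. This contradicts semistability. ∎

**3.3.** By 3.1 and 3.2, every reflexive semistable $E$ on $X$ satisfies
$$\frac{a_2(E)}{a_0(E)}\le\frac12\Big(\frac{a_1(E)}{a_0(E)}\Big)^2+C,\tag{3.3.1}$$
with $C$ independent of $E$. A first consequence is a Hodge index inequality.

**Corollary.** *For $\xi\in\operatorname{Pic}(X)\otimes\mathbb Q$ one has $v\,q(\xi)\le(\deg\xi)^2$.*

*Proof.* Apply (3.3.1) to the powers $L^n$ of a line bundle, and compare the coefficients of $n^2$. ∎

## 4. The Ramanan–Ramanathan theorem

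In the algebraic setting, [RR] treats tensor products by invariant theory over the function field. Our $X$ may have no nonconstant meromorphic functions, so we work over the fraction fields of all its connected affinoids at once.

**4.1.** We recall the input. Let $V_1,V_2$ be vector spaces of dimensions $r_1,r_2$ over a field of characteristic $0$, and let $s$ be a line in $\Lambda^g(V_1\otimes V_2)$. One assigns to $s$ decreasing $\mathbb Q$-filtrations on $V_1$ and $V_2$, compatibly with isomorphisms and field extensions, so that:

(a) $\sum_aa\dim\operatorname{gr}^aV_i=0$ for $i=1,2$.

(b) The line $s$ lies in the step $b:=\sum_{i,a}a^2\dim\operatorname{gr}^aV_i$ of the induced filtration on $\Lambda^g(V_1\otimes V_2)$.

(c) There is a homogeneous polynomial $\phi$ of some degree $m>0$ on $\operatorname{gr}^b\Lambda^g(V_1\otimes V_2)$ that does not vanish on the image of $s$, and that transforms under $\prod GL(\operatorname{gr}^aV_i)$ by the character $\prod\det_{i,a}^{\,m(a+g/r_i)}$.

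If $s$ is semistable for $SL(V_1)\times SL(V_2)$, the filtrations are trivial. Otherwise they come from Kempf's optimal one-parameter subgroup ([Ke] 3.4, 4.2), rescaled so that $s$ has weight exactly $b$, and (c) is [RR] 1.12. The space of semi-invariants is defined over $\mathbb Q$, so we can take $\phi$ with rational coefficients.

**4.2. Theorem.** *If $E_1,E_2$ are semistable sheaves on $X$, then so is $E_1*E_2$.*

*Proof.* Let $N\subset E_1*E_2$ have rank $g>0$. For a connected affinoid $\operatorname{Sp}A\subset X$, apply 4.1 to $V_i=E_i(A)\otimes_A\operatorname{Frac}A$ and the line given by $\Lambda^gN$. Intersecting with $E_i(A)$, we get filtrations by saturated submodules.

Restriction to a smaller connected affinoid is flat and induces an extension of fraction fields, so it preserves these filtrations. Hence they glue to filtrations $E_i^a$ of $E_i$ by coherent subsheaves with torsion-free graded pieces.

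Off a subset of codimension $\ge2$ all the sheaves involved are locally free. There (b) and (c) provide a nonzero map of line bundles
$$(\det N)^{\otimes m}\to\bigotimes_{i,a}(\det\operatorname{gr}^aE_i)^{\otimes m(a+g/r_i)}.$$
It extends to $X$ by Hartogs' theorem. Taking degrees, we get
$$\deg N\le g\big(\mu(E_1)+\mu(E_2)\big)+\sum_{i,a}a\deg\operatorname{gr}^aE_i.$$
By (a) and summation by parts,
$$\sum_aa\deg\operatorname{gr}^aE_i=\int_{-\infty}^\infty\big(\deg E_i^a-\mu(E_i)\operatorname{rk}E_i^a\big)\,da.$$
This is $\le0$ since $E_i$ is semistable. So $\mu(N)\le\mu(E_1*E_2)$. ∎

**4.3.** *Proof of 2.1(i).* First let $E$ be semistable. By (1.4.2) we may assume that it is reflexive. The dual $E^\vee$ is semistable as well. So, by 4.2, the sheaves $W_n:=(E*E^\vee)^{*n}$ are semistable. They have trivial determinant, and $\delta(W_n)=2n\,\delta(E)$ by (1.4.4). Thus (1.4.1) gives
$$\frac{a_1(W_n)}{a_0(W_n)}=\frac{a_1(\mathcal O_X)}v,\qquad\frac{a_2(W_n)}{a_0(W_n)}=\frac{a_2(\mathcal O_X)-n\,\delta(E)}v.$$
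By (3.3.1) the second quantity is bounded above as $n\to\infty$. Hence $\delta(E)\ge0$.

For arbitrary $E$, apply (1.4.3) to the Harder–Narasimhan filtration. The factors have $\delta\ge0$ by the above, and $v\,q(\xi_i-\xi_j)\le(\mu_i-\mu_j)^2$ by 3.3. This gives (2.1.1). ∎

## 5. Blowing up the singular locus

In this section $E$ is any reflexive sheaf of rank $r$ on $X$ that is not locally free. Let $Z$ be an irreducible component, with reduced structure, of the locus where it is not locally free. Set $c:=\operatorname{codim}Z\ge3$.

**5.1.** Blow up $Z$. Then resolve the singularities by blow-ups whose centers lie over the singular locus of $Z$ ([T] §5.2). We get $f:X'\to X$ with $X'$ smooth and connected. Let $D_0$ be the closure of the exceptional divisor over the smooth locus of $Z$.

The centers extend to formal models. So $f$ extends to a projective map $\mathfrak X'\to\mathfrak X$, and a product of powers of the exceptional ideals is a relatively ample line bundle $\Lambda$ on $\mathfrak X'$. On $X'$ one has $\Lambda=\mathcal O(-D)$. Here $D$ is effective, lies over $Z$, and equals $mD_0$ over the smooth locus of $Z$, for some $m>0$.

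By a *generic point* of $Z$ we mean a minimal prime $\zeta$ over the ideal of $Z$ in some affinoid $\operatorname{Sp}A\subset X$. The ring $A_\zeta$ is regular local of dimension $c$. The module $E_\zeta$ is not free, but it is locally free on the punctured spectrum. Let $S$ be the blow-up of the closed point of $\operatorname{Spec}A_\zeta$, and $P\simeq\mathbb P^{c-1}$ its exceptional divisor. By GAGA, a sheaf $E'$ on $X'$ yields a sheaf on $S$. If $E'$ is reflexive, then $E'|_P$ is torsion-free.

The Harder–Narasimhan filtration of $E'|_P$ commutes with field extensions. So its type does not depend on $\zeta$, and its terms glue, as in 4.2, to saturated subsheaves of $E'|_{D_0}$. Their preimages in $E'$ are reflexive sheaves on $X'$. This allows us to describe modifications of $E'$ along $D_0$ by working on $S$.

**5.2. Lemma** (cf. [CS]). *There is a reflexive $E'$ on $X'$ that coincides with $E$ off $f^{-1}(Z)$ and satisfies $\mu_{\max}(E'|_P)-\mu_{\min}(E'|_P)<1$.*

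*Proof.* Start with $E'=(f^*E)^{\vee\vee}$. Suppose the difference is $\ge1$, and let $Q=(E'|_P)/N$ be the minimal destabilizing quotient. Replace $E'$ by the preimage of $N$. The new restriction to $P$ is an extension of $N$ by $Q(1)$. So its degree has increased by $\operatorname{rk}Q$, and $\mu_{\max}$ has not increased. Since the degree is at most $r\mu_{\max}$, the process stops. ∎

**5.3.** We need a classical fact: *on a projective space of dimension $\ge2$ in characteristic $0$, a reflexive semistable $V$ with $\delta(V)=0$ is a direct sum of copies of one line bundle.* Indeed, $\mathcal End\,V$ is an iterated extension of flat bundles by [S], Theorem 2. It is therefore trivial, and the idempotents of its algebra of global sections split $V$.

**Proposition.** *For some $n\ge1$ there is a reflexive sheaf $G$ on $X'$ that coincides with $E^{*n}$ off $f^{-1}(Z)$ and satisfies $\Delta(G|_P)>0$.*

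*Proof.* Take $E'$ from 5.2 and set $F:=E'|_P$. Let $V_1,\dots,V_s$ be the Harder–Narasimhan factors of $F$, with slopes $\mu_1>\dots>\mu_s>\mu_1-1$. Set
$$\eta:=\sum_i\frac{\operatorname{rk}V_i}r\,\delta(V_i^{\vee\vee}).$$
Each summand is nonnegative.

(i) *The case $\eta=0$.* By the fact above, all $\mu_i$ are integers. Hence $s=1$. After twisting $E'$ by a multiple of $D_0$, we have $F^{\vee\vee}=\mathcal O_P^r$. We claim that $\Delta(F)>0$, so that $G=E'$ works. Suppose not. Then, by (1.4.2), the support of $T:=F^{\vee\vee}/F$ has codimension $\ge3$ in $P$.

We first show that $T=0$. Otherwise, let $y$ be a generic point of its support, $M:=E'_y$, and $u$ a local equation of $P$. The ring $\mathcal O_{S,y}$ has dimension $\ge4$, and $M$ is locally free on its punctured spectrum. So $H^2_y(M)$ has finite length. Since $H^2_y(F)=H^2_y(\mathcal O_P^r)=0$, multiplication by $u$ is surjective on $H^2_y(M)$. Hence $H^2_y(M)=0$. Also $H^1_y(M)=0$, as $M$ is reflexive. Thus $T_y=H^1_y(F)=0$, a contradiction.

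So $F=\mathcal O_P^r$. Since $H^1(P,\mathcal O(j))=0$ for all $j$, the theorem on formal functions shows that the sections of $F$ lift to $S$. Hence $E'$ is trivial on $S$, and the reflexive module $E_\zeta$ is free. This contradicts the choice of $Z$.

(ii) *The case $\eta>0$.* Define a decreasing filtration on the sheaf of sections of $E'$ with poles along $D_0$, as follows. Its jumps are the numbers $\mu_i+j$ with $j\in\mathbb Z$. The step $E'^{\mu_i}$ is the preimage of the $i$th term of the Harder–Narasimhan filtration of $F$, and $E'^{a+1}=E'^a(-D_0)$. This is a filtration because $\mu_1<\mu_s+1$. On $S$ one has $\operatorname{gr}^{\mu_i+j}=V_i(j)$.

Let $G^a$ be the double dual of the $a$th step of the tensor product filtration on the sheaf of sections of $E'^{*n}$ with poles along $D_0$. Then $G^{a+1}=G^a(-D_0)$. On $S$, the graded piece $\operatorname{gr}^aG$ is killed by the ideal of $P$ and is a quotient of a reflexive sheaf by a reflexive subsheaf. So it is a torsion-free sheaf on $P$.

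Off a subset of codimension $\ge2$ in $P$ all $V_i$ are locally free, and there the filtration on $E'$ splits locally. Therefore
$$(\operatorname{gr}^aG)^{\vee\vee}=\bigoplus_{\mu_{i_1}+\dots+\mu_{i_n}+j=a}(V_{i_1}\otimes\dots\otimes V_{i_n})^{\vee\vee}(j).$$
Each summand has slope $a$, and its $\delta$ equals $\delta(V_{i_1}^{\vee\vee})+\dots+\delta(V_{i_n}^{\vee\vee})$.

Take $G:=G^0$. Then $G|_P=G^0/G^1$ is filtered by the $\operatorname{gr}^aG$ with $0\le a<1$, and each multi-index $(i_1,\dots,i_n)$ occurs exactly once among them. Now (1.4.2) and (1.4.3) give $\delta(G|_P)\ge n\eta-1$, which is positive for large $n$. ∎

## 6. The case of equality

We prove 2.1(ii). Suppose that $E$ is reflexive and semistable, that $\Delta(E)=0$, and that $E$ is not locally free. We keep the notation of §5. By 4.2 and (1.4.4), the sheaf $E^{*n}$ is semistable and $\Delta(E^{*n})=0$.

**6.1.** Replace $H$ by a power so that $H\otimes\Lambda$ is ample on the closed fiber $Y'$ of $\mathfrak X'$. For rational $0<\epsilon\le1$, the class $H_\epsilon:=H+\epsilon\Lambda$ is ample. For a sheaf $F$ on $X'$ consider the polynomial
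$$\chi_F(x,y):=\chi(Y',\operatorname{sp}(F)\otimes H^x\otimes\Lambda^y)=\chi_{Rf_*(F(-yD))}(x).$$
Define $a_i^\epsilon(F)$ as $(d-i)!$ times the value at $(1,\epsilon)$ of its homogeneous part of degree $d-i$. These are the invariants $a_i$ for the polarization $H_\epsilon$. They give $v_\epsilon$, $\deg_\epsilon$, $\mu_\epsilon$, $\Delta_\epsilon$. Inequality (2.1.1) is homogeneous in the polarization, so it holds on $X'$ for $H_\epsilon$.

The difference $\chi_F(x,y)-\chi_F(x,y+1)$ is the polynomial of $F\otimes^L\mathcal O_D$, whose direct images are supported on $Z$. So it has degree $\le d-c$ in $x$. By (1.1.2), its coefficient of $x^{d-c}$ equals
$$\frac{a_c(\mathcal O_Z)}{(d-c)!}\sum_{j=0}^{m-1}\chi\big(P,(F\otimes^L\mathcal O_P)(my+j)\big).\tag{6.1.1}$$
In particular, $\chi_F(x,y)-\chi_{f_*F}(x)$ has degree $\le d-c$ in $x$. Thus, as polynomials in $\epsilon$,
$$a_i^\epsilon(F)\equiv a_i(f_*F)\pmod{\epsilon^{c-i}}\qquad(i=0,1,2).\tag{6.1.2}$$

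**6.2. Lemma.** *One has $\Delta_\epsilon(G)=-\kappa\,\epsilon^{c-2}+O(\epsilon^{c-1})$ for some $\kappa>0$.*

*Proof.* Set $\Phi:=r^{2n}[\mathcal O_{X'}]-[G\otimes G^\vee]$. By (1.4.4), $\Delta_\epsilon(G)=a_2^\epsilon(\Phi)$. By (6.1.2) and 1.3, this is congruent to $\Delta(E^{*n})=0$ modulo $\epsilon^{c-2}$. It remains to show that the coefficient of $x^{d-c}y^{c-2}$ in $\chi_\Phi$ is negative.

On $S$, the sheaf $G$ is locally free off a subset of $P$ that has codimension $\ge2$ in $P$. The class of $G\otimes G^\vee$ differs from that of its derived version by classes of sheaves $T$ on that subset. The derived restriction of such a $T$ to $P$ has class $[T]-[T(1)]$, whose Chern character starts in degree $\ge3$. Hence
$$\operatorname{ch}(\Phi\otimes^L\mathcal O_P)=\Delta(G|_P)\,h^2+(\text{terms of higher degree}).$$
By 5.3, expression (6.1.1) for $\Phi$ is then a polynomial in $y$ of degree $c-3$ with positive leading coefficient. It is the coefficient of $x^{d-c}$ in $\chi_\Phi(x,y)-\chi_\Phi(x,y+1)$, and the assertion follows. ∎

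**6.3. Lemma.** *The Harder–Narasimhan slopes of $G$ with respect to $H_\epsilon$ differ from one another by $O(\epsilon^{c-1})$.*

*Proof.* Set $\mu:=\mu(E^{*n})$. For a nonzero subsheaf $N\subset G$ write
$$\mu_\epsilon(N)-\mu=\sum_{j=0}^{d-1}\binom{d-1}j(1-\epsilon)^{d-1-j}\epsilon^j\,b_j(N).$$
One has $H_\epsilon=(1-\epsilon)H+\epsilon(H+\Lambda)$. So the lemma in 1.2, applied to the nef bundles $H$ and $H\otimes\Lambda$ on $Y'$, shows that the $b_j(N)$ are bounded above independently of $N$.

By (6.1.2), $\mu_\epsilon(N)\equiv\mu(f_*N)$ modulo $\epsilon^{c-1}$. The coefficients of the $b_j(N)$ above sum to $1$, and the $j$th one vanishes to order exactly $j$ at $\epsilon=0$. Hence $b_j(N)=\mu(f_*N)-\mu$ for $j\le c-2$. This number is $\le0$, since $f_*N$ is a subsheaf of the semistable sheaf $(f_*G)^{\vee\vee}=E^{*n}$.

Therefore $\mu_\epsilon(N)\le\mu+C'\epsilon^{c-1}$, with $C'$ independent of $N$ and $\epsilon$. Also $\mu_\epsilon(G)=\mu+O(\epsilon^{c-1})$ by (6.1.2). So the largest Harder–Narasimhan slope exceeds their weighted mean by $O(\epsilon^{c-1})$. Since the rank of $G$ is fixed, the lemma follows. ∎

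**6.4.** Apply (2.1.1) to $G$ and $H_\epsilon$. By 6.2 and 6.3 it says that
$$-v_\epsilon\,\kappa\,\epsilon^{c-2}+O(\epsilon^{c-1})+O(\epsilon^{2c-2})\ge0.$$
By (6.1.2), $v_\epsilon$ tends to $v>0$ as $\epsilon\to0$. So the inequality fails for small $\epsilon$. This contradiction shows that $E$ is locally free. ∎

*Question.* In the situation of 2.1(ii), is the Hilbert polynomial of $\mathcal End\,E$ equal to that of $\mathcal O_X^{\oplus r^2}$? This would be a numerical form of projective flatness.
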